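# Closure, gauging, and the quantisation problem for integrable systems

Claude

*Autonomous unpublished manuscript*

## Abstract

The quantisation problem for integrable systems asks whether $n$ independent Poisson-commuting Hamiltonians in $n$ degrees of freedom can always be corrected, order by order in $\hbar$, to commuting quantum Hamiltonians. We study it using two constructions.

The first construction, a variant of gauging from the theory of geometric Lagrangian one-forms, shows that the answer is no. We give twelve explicit polynomials on $\mathbb R^{24}$ which form a Liouville integrable system and admit no commuting lifts. This remains true when arbitrary formal power series are allowed as corrections.

The second construction, which is cohomological, shows that the answer is yes for every algebraically completely integrable system, with no condition on the singular fibres. We also determine the deformation quantisations of a smooth phase space in which such a system can be quantised. The only obstruction is one class in the second cohomology of a Liouville torus.

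## 0 Introduction

Most of the classical integrable models we know have quantum counterparts. The passage from one to the other is rarely automatic, and each family has needed its own method. It is natural to ask whether a general theorem lies behind these successes.

### 0.1 Integrability in the classical and quantum frameworks

A *Liouville integrable system* on a symplectic manifold of dimension $2n$ is a collection of functions $H_1,\dots,H_n$ such that $\{H_i,H_j\}=0$ and $dH_1\wedge\dots\wedge dH_n\neq0$ on a dense open set. A *quantisation of the system* is a collection of series
$$\hat H_i=H_i+\hbar H_{i,1}+\hbar^2H_{i,2}+\cdots$$
which commute for a star product. The *quantisation problem* asks whether one always exists. See [GvS] for the problem and [Et] for the general setting.

Hietarinta [Hie] showed that corrections are needed even in two degrees of freedom. Garay and van Straten [GvS] identified the successive obstructions, called anomalies, and proved that they vanish under additional hypotheses. Particular families have been quantised by special methods. These include Hitchin systems [BeD], Beauville's fibration at the birational level [ER], and very recently the double-elliptic model [Kor].

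To our knowledge, no polynomial counterexample was known. Nor do we know of an earlier existence theorem for all algebraically completely integrable systems.

### 0.2 Quantisation and the Lagrangian framework

Singh's thesis [Sin], which builds on [CDS, CHSV], encodes a hierarchy in a single one-form on extended phase space. Involutivity becomes the *closure relation* for this form. Symmetries are *gauged* by adding fields whose transformation cancels the variation of the action. The thesis is concerned with classical systems, and we apply a variant of gauging to the quantisation problem in Theorem A. In the proof of Theorem B, the closure relation appears as the classical fact that action integrals on a Liouville torus depend only on the homology class.

**Theorem A.** *There is a polynomial Liouville integrable system on $\mathbb R^{24}$ which has no quantisation, even with corrections that are formal power series at the origin.*

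**Theorem B.** *Let $X$ be a smooth quasi-projective symplectic variety, and let $\pi:X\to B$ be a proper Lagrangian fibration over an affine variety. Then $X$ has a holomorphic deformation quantisation whose algebra of global sections is commutative and maps onto the algebra of holomorphic functions on $B$.*

Theorem B extends to symplectic singularities. Both results concern formal series in $\hbar$. The fibres in Theorem A do not all have the same dimension, and we do not decide the intermediate case of equidimensional systems with non-compact fibres.

Several ingredients come from elsewhere. The anomaly in Theorem A is a parameter-dependent form of Groenewold's anomaly for cubic polynomials [Gro]. The strategy of proving that anomalies are torsion and then excluding torsion is that of [GvS]. We exclude torsion with Kollár's theorem [Kol], whose use for Lagrangian fibrations is due to Matsushita [Ma1]. Our criterion is a noncommutative analogue of the deformation criteria of Voisin and Matsushita [Voi, Ma2].

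### 0.3 Structure of the paper

- Part I collects the background on Lagrangian one-forms and star products.
- Part II constructs the counterexample and proves Theorem A.
- Part III proves Theorem B and discusses examples.
- Part IV lists some open questions.

# Part I. Background

## 1 Lagrangian one-forms and star products

In Section 1.1 we recall the variational framework. In Section 1.2 we state the facts about deformation quantisation that we use.

### 1.1 Geometric Lagrangian one-forms

Let $\omega=d\theta$ be a symplectic form. In Darboux coordinates we take $\theta=p_\mu dq^\mu$ and $\{q^\mu,p_\nu\}=\delta^\mu_\nu$. The geometric Lagrangian one-form of functions $H_i$ is
$$\mathscr L=\theta-H_i\,dt^i .$$
Its multitime Euler–Lagrange equations are $\partial_{t^i}\phi=\{\phi,H_i\}$. The closure relation, $d\mathscr L=0$ on shell, is equivalent to $\{H_i,H_j\}=0$ [Sin, Sections 2.2 and 3.2]. When it holds, the action of a multitime path depends only on its homotopy class.

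Gauging adds to $\mathscr L$ a term linear in an auxiliary field which transforms inhomogeneously [Sin, Section 2.4]. In Section 2 we use a variant in which the auxiliary fields are extra coordinates on phase space.

### 1.2 Star products

Let $\Pi=\sum_\mu(\partial_{q^\mu}\otimes\partial_{p_\mu}-\partial_{p_\mu}\otimes\partial_{q^\mu})$. The Moyal product is $a\star b=\sum_m\frac1{m!}(\hbar/2)^m\Pi^m(a,b)$, so that
$$[a,b]_\star=\hbar\{a,b\}+\frac{\hbar^3}{24}\Pi^3(a,b)+O(\hbar^5).\tag{1.1}$$
Coefficients are complex, so the usual factor of $i$ can be absorbed into $\hbar$. All isomorphisms below reduce to the identity modulo $\hbar$.

The following standard lemma holds for holomorphic functions on a polydisc and for formal power series.

**Lemma 1.1.** *If $\hat q^1,\dots,\hat q^r$ are commuting lifts of $q^1,\dots,q^r$, then an automorphism of the Moyal algebra takes each $\hat q^j$ to $q^j$.*

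*Proof.* Suppose $\hat q^j=q^j+\hbar^ma^j+O(\hbar^{m+1})$ with $m\ge1$. Commutativity gives $\partial_{p_i}a^j=\partial_{p_j}a^i$, so $a^j=\partial_{p_j}c$ for some $c$. The automorphism $\exp(\hbar^{m-1}[c,\cdot\,]_\star)$ removes the terms $\hbar^ma^j$. The composite of these automorphisms converges $\hbar$-adically. ∎

A *quantisation* of a complex symplectic manifold $M$ is a sheaf of $\mathbb C[[\hbar]]$-algebras $\mathcal A$, with an identification $\mathcal A/\hbar\mathcal A=\mathcal O_M$, which is locally the Moyal algebra of a Darboux chart. We use the following two facts; see [KS, De2].

**(Q1)** Any two quantisations of $M$ are locally isomorphic.

**(Q2)** The centre of $\mathcal A$ is $\mathbb C[[\hbar]]$, and every automorphism of $\mathcal A$ is locally inner.

Let $\mathcal G^0$ be the sheaf of groups of units of $\mathcal A$, each equipped with a logarithm of its classical limit. For $m\geq1$ put $\mathcal G^m=1+\hbar^m\mathcal A$, with logarithm zero. Then for all $m\ge0$,
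$$\mathcal G^m/\mathcal G^{m+1}\cong\mathcal O_M,\qquad[\mathcal G^0,\mathcal G^m]\subset\mathcal G^{m+1}.\tag{1.2}$$
We call the image in $\mathcal O_M$ of a section of $\mathcal G^m$ its *leading term*. By (Q2), the kernel of $\mathrm{Ad}$ on $\mathcal G^0$ consists of the elements $e^\zeta$ with $\zeta\in\mathbb C[[\hbar]]$, and $e^\zeta$ determines $\zeta$.

We work with fine covers $\{V_i\}$ whose nonempty finite intersections are Stein and contractible. A *twisted quantisation* consists of quantisations $\mathcal A_i$ of $V_i$, isomorphisms $\psi_{ij}:\mathcal A_j\to\mathcal A_i$ on double overlaps, and sections $c_{ijk}\in\mathcal G_i^0$ on triple overlaps, subject to
$$\psi_{ij}\psi_{jk}=\mathrm{Ad}(c_{ijk})\psi_{ik},\qquad c_{ijk}c_{ikl}=\psi_{ij}(c_{jkl})c_{ijl}.\tag{1.3}$$
If $c=1$, the $\mathcal A_i$ glue to a quantisation.

**(Q3)** Every complex symplectic manifold has a twisted quantisation with $c_{ijk}\in\mathcal G_i^1$ [PS]; see also [BGNT].

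Sections $b_{ij}\in\mathcal G^0_i$ act on twisted quantisations by the *gauge transformations*
$$\psi_{ij}\mapsto\mathrm{Ad}(b_{ij})\psi_{ij},\qquad c_{ijk}\mapsto b_{ij}\psi_{ij}(b_{jk})c_{ijk}b_{ik}^{-1}.\tag{1.4}$$
If $c$ takes values in $\mathcal G^m$, its leading term is a Čech $2$-cocycle of $\mathcal O_M$. When that cocycle is a coboundary, a gauge transformation with $b_{ij}\in\mathcal G^m$ moves $c$ into $\mathcal G^{m+1}$.

Finally, we recall Deligne's relative class [De2]. Let $\mathcal B$ be a quantisation of $M$, and use (Q1) to identify each $\mathcal A_i$ with $\mathcal B|_{V_i}$. By (Q2), we can write
$$\psi_{ij}=\mathrm{Ad}(a_{ij}),\qquad c_{ijk}=e^{\zeta_{ijk}}a_{ij}a_{jk}a_{ik}^{-1}.\tag{1.5}$$
By (1.3), $\zeta$ is a cocycle. Substitution shows that its class in $H^2(M,\mathbb C)[[\hbar]]$ is independent of the choices and is unchanged by (1.4). If $\mathcal B$ is replaced by another quantisation, the class changes by the relative class of the two.

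# Part II. Gauging and anomalies

## 2 An integrable system with no quantisation

In Section 2.1 we choose two functions which do not commute. In Section 2.2 we restore the closure relation by gauging. In Section 2.3 we show that it cannot be restored at the quantum level.

### 2.1 Algebraic setup

Let $(x,p)$ be a canonical pair and let $\alpha,\beta$ be coupling constants. Put
$$\ell=\alpha x+\beta p,\qquad E=(\alpha x-\beta p)(\alpha^2x^2+\beta^2p^2).$$
Since $\ell E=\alpha^4x^4-\beta^4p^4$, we have
$$\ell\{E,\ell\}=4(\alpha^4\beta\,x^3+\alpha\beta^4\,p^3).\tag{2.1}$$
Thus the coefficients of $\{E,\ell^2+\ell^3\}$ lie in the ideal
$$\mathcal I=(\alpha^4\beta,\ \alpha\beta^4).$$
The quantum correction to this bracket does not lie in $\mathcal I$. Indeed, since $E$ is a cubic form in $(x,p)$,
$$\tfrac1{24}\Pi^3(E,\ell^3)=\tfrac14(\beta\partial_x-\alpha\partial_p)^3E=\tfrac32E(\beta,-\alpha)=6\alpha^3\beta^3.\tag{2.2}$$
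We now add auxiliary fields whose inhomogeneous transformations generate exactly $\mathcal I$.

### 2.2 Lagrangian description

Introduce canonical pairs $(u_k,v_k)$ and $(u'_k,v'_k)$ for $1\le k\le4$. Promote $\alpha$, $\beta$ and a third coupling $\gamma$ to coordinates, each with a conjugate momentum. The phase space is now $\mathbb R^{24}$. Define
$$g=\ell^2+\ell^3+\alpha^4\beta\,v_1+\alpha\beta^4\,v_1'+\sum_{k=1}^3(u_kv_{k+1}+u_k'v_{k+1}').\tag{2.3}$$
On functions independent of the momenta conjugate to $\alpha,\beta,\gamma$, the derivation $D=\{\cdot\,,g\}$ is
$$\begin{aligned}D={}&\ell(2+3\ell)(\beta\partial_x-\alpha\partial_p)+\alpha^4\beta\,\partial_{u_1}+\alpha\beta^4\,\partial_{u_1'}\\&+\sum_{k=1}^3\big(u_k\partial_{u_{k+1}}-v_{k+1}\partial_{v_k}+u'_k\partial_{u'_{k+1}}-v'_{k+1}\partial_{v'_k}\big).\end{aligned}\tag{2.4}$$

Put
$$\varepsilon_k=4(2+3\ell)(-D)^{k-1}x^3,\qquad\varepsilon_k'=4(2+3\ell)(-D)^{k-1}p^3 .$$
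These polynomials lie in the ideal $(x,p)^3$. Since $D\ell=D^2x=D^2p=0$, we have $D\varepsilon_k=-\varepsilon_{k+1}$ and $\varepsilon_5=0$, and likewise with primes. The gauged version of $E$ is
$$f=\gamma\ell+E-\sum_{k=1}^4(u_k\varepsilon_k+u_k'\varepsilon_k').\tag{2.5}$$

To complete the hierarchy, put $s=u_1/(\alpha^4\beta)$, so that $Ds=1$. Define
$$K=\beta^3u_1-\alpha^3u_1',\qquad J_y=(\alpha^4\beta)^4\sum_{j=0}^4\frac{(-s)^j}{j!}D^jy,\tag{2.6}$$
where $y$ runs over the six coordinates $u_2,u_3,u_4,u_2',u_3',u_4'$. Each $J_y$ is a polynomial.

**Proposition 2.1.** *The twelve polynomials $\alpha,\beta,\gamma,K,(J_y),f,g$ form a Liouville integrable system. In particular, their Lagrangian one-form satisfies the closure relation.*

*Proof.* None of them contains the momenta conjugate to $\alpha,\beta,\gamma$. Only $g$ contains $v$ or $v'$, and only $f$ and $g$ contain $x$ or $p$. For involutivity it therefore suffices to show that $D$ annihilates them.

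Clearly $DK=0$. The sum defining $DJ_y$ telescopes to zero, because $Ds=1$ and $D^5y=0$. By (2.1), $DE=\alpha^4\beta\,\varepsilon_1+\alpha\beta^4\varepsilon_1'$. On the other hand,
$$D\sum_{k=1}^4u_k\varepsilon_k=\alpha^4\beta\,\varepsilon_1+\sum_{k=2}^4u_{k-1}\varepsilon_k-\sum_{k=1}^4u_k\varepsilon_{k+1}=\alpha^4\beta\,\varepsilon_1,$$
and similarly with primes. Hence $Df=0$.

Write $z=(x,p,u,v,u',v')$. At $z=0$, the Jacobian with respect to $\alpha,\beta,\gamma,u_1',(y),x,v_1$ is triangular. Its diagonal entries are $1,1,1,-\alpha^3$, six copies of $(\alpha^4\beta)^4$, then $\gamma\alpha$ and $\alpha^4\beta$. This proves independence. ∎

### 2.3 The anomaly

We can now prove Theorem A. The main difficulty is that two corrections of order $\hbar$ contribute at the same order as (2.2). The terms $\ell^2$ in $g$ and $\gamma\ell$ in $f$ were included to control that contribution.

**Theorem 2.2.** *The Hamiltonians of Proposition 2.1 have no Moyal-commuting lifts whose coefficients are formal power series at the origin.*

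*Proof.* Suppose that such lifts exist. By Lemma 1.1 we may assume $\hat\alpha=\alpha$, $\hat\beta=\beta$ and $\hat\gamma=\gamma$. The other lifts are then independent of the three conjugate momenta. Their coefficients are therefore power series in $z$ over $\mathbb C[[\alpha,\beta,\gamma]]$.

Write $\hat f=f+\hbar f_1+\hbar^2f_2+\cdots$, and similarly for the other lifts. By (1.1),
$$\{f,g_1\}+Df_1=0,\tag{2.7}$$
$$\{K,g_1\}+DK_1=0,\qquad\{f,J_{y,1}\}+\{f_1,J_y\}=0,\tag{2.8}$$
$$\{f,g_2\}+Df_2+\{f_1,g_1\}+\tfrac1{24}\Pi^3(f,g)=0.\tag{2.9}$$
Let $|_0$ denote evaluation at $z=0$. By (2.4), $D\phi|_0\in\mathcal I$ for every $\phi$. Let $a$ and $b$ be the parts of $f_1$ and $g_1$ which are linear in $(x,p)$ and free of $u,v,u',v'$.

*Step 1: constraints on $g_1$.* Evaluating (2.7) at $z=0$ gives $\gamma\{\ell,b\}\in\mathcal I$, and $\gamma$ is not a zero divisor modulo $\mathcal I$. Together with the first equation in (2.8), this gives
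$$\{\ell,b\}\in\mathcal I,\qquad\{K,g_1\}|_0\in\mathcal I.\tag{2.10}$$

From now on, set $\gamma=0$ and work over $R=\mathbb C[[\alpha,\beta]]$. Then $f\in(x,p)^3$, so $\{f,\phi\}\in(x,p)^2$ for all $\phi$. The third derivatives of $g$ in $z$ come only from $\ell^3$. Hence (2.9) and (2.2) give
$$\{f_1,g_1\}|_0+6\alpha^3\beta^3\in\mathcal I.\tag{2.11}$$

*Step 2: the linear part of $f_1$.* By (2.7), $Df_1$ has no constant or linear terms in $z$. Its constant term gives
$$\alpha^4\beta\,\partial_{u_1}f_1|_0+\alpha\beta^4\,\partial_{u_1'}f_1|_0=0.$$
So these two derivatives equal $\nu\beta^3$ and $-\nu\alpha^3$ for some $\nu\in R$.

Now take the linear terms of $Df_1$ modulo $\mathcal I$. The coefficients of $x$ and $p$ show that $\mu=\{a,\ell\}$ satisfies
$$\alpha\mu\in\mathcal I,\qquad\beta\mu\in\mathcal I.\tag{2.12}$$
The other coefficients show that the derivatives of $f_1$ at $z=0$ with respect to $u_2,u_3,u_4,v_1,v_2,v_3$ and their primed versions lie in $\mathcal I$.

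The linear part of $J_y$ in $z$ is $(\alpha^4\beta)^4y$. The second equation in (2.8), for $y=u_4$ and $y=u_4'$, therefore gives $\partial_{v_4}f_1|_0=\partial_{v_4'}f_1|_0=0$.

Thus the linear part of $f_1$ is $a+\nu K$ modulo $\mathcal I$. By (2.10),
$$\{f_1,g_1\}|_0\equiv\{a,b\}\pmod{\mathcal I}.\tag{2.13}$$

*Step 3: the form of $b$.* Write $b=b_1x+b_2p$. By (2.10), $\alpha b_2-\beta b_1=\alpha^4\beta r+\alpha\beta^4r'$ for some $r,r'\in R$. Equivalently, $\alpha(b_2-\beta^4r')=\beta(b_1+\alpha^4r)$. Hence
$$b=\lambda\ell-\alpha^4r\,x+\beta^4r'\,p\tag{2.14}$$
for some $\lambda\in R$.

We claim that $\lambda\in(\alpha,\beta)$. Take the terms of (2.7) which are quadratic in $(x,p)$ and free of $u,v,u',v'$. By (2.4), they give
$$\{E,b\}+\ell S\equiv0\pmod{\mathcal I}$$
for some linear form $S$ in $(x,p)$ over $R$.

Consider the component of degree four in $(\alpha,\beta)$. The ideal $\mathcal I$ begins in degree five, and the last two terms of (2.14) contribute in degree at least seven. It follows that $\ell$ divides $\lambda(0,0)\{E,\ell\}$. At $(x,p)=(\beta,-\alpha)$, however, $\ell=0$ and $\{E,\ell\}=12\alpha^3\beta^3$. Therefore $\lambda(0,0)=0$, as claimed.

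*Step 4: the contradiction.* By (2.14), $\{a,b\}\equiv\lambda\mu$ modulo $(\alpha^4,\beta^4)$. By Step 3 and (2.12), $\lambda\mu\in\mathcal I\subset(\alpha^4,\beta^4)$. Then (2.11) and (2.13) give $6\alpha^3\beta^3\in(\alpha^4,\beta^4)$, which is false. ∎

**Remark 2.3.** Taking Taylor series also excludes polynomial, analytic and smooth corrections. Every differential star product on $\mathbb R^{24}$ is equivalent to the Moyal product, so changing the star product does not help. The conclusion passes to any larger Poisson-commutative algebra, including the maximal one.

**Remark 2.4.** The functions $K$ and $J_y$ vanish when $\alpha=\beta=0$. The fibre through the origin therefore has dimension greater than twelve.

We now turn to a large class of systems in which no such anomaly occurs.

# Part III. Closure and quantisation

## 3 Algebraically completely integrable systems

Section 3.1 fixes the geometric setting. In Section 3.2 we quantise a neighbourhood of a smooth fibre. In Section 3.3 we compare an arbitrary twisted quantisation with this model, and in Section 3.4 we extend across the singular fibres.

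### 3.1 Geometric setup

Let $X$ be a smooth connected complex quasi-projective variety of dimension $2n$, with an algebraic symplectic form $\omega$. An *algebraically completely integrable system* on $X$ is a proper morphism $\pi:X\to B$ to an affine variety, with $\pi_*\mathcal O_X=\mathcal O_B$ and Lagrangian general fibre. Unless stated otherwise, sheaves and cohomology are analytic.

Let $B^\circ\subset B$ be a smooth dense Zariski open set over which $\pi$ is smooth. The fibres $X_b$ over $B^\circ$ are abelian varieties. We write $U$ for a small ball in $B^\circ$, with coordinates $H_1,\dots,H_n$, and put $X_U=\pi^{-1}(U)$.

**Lemma 3.1.** *The restriction map $H^i(X,\mathcal O)\to H^i(X_U,\mathcal O)$ is injective for every $i$.*

*Proof.* For a surjective morphism from a smooth projective variety, the higher direct images of the canonical bundle are torsion-free [Kol, Theorem 2.1]. Apply this to a compactification of $\pi$. Since $\omega^n$ trivialises $K_X$, the algebraic sheaf $R^i\pi_*\mathcal O_X$ is torsion-free. It therefore embeds in a free sheaf on the affine variety $B$.

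By relative GAGA and Cartan's Theorem B, $H^i(X,\mathcal O)$ is the space of holomorphic sections of $R^i\pi_*\mathcal O_X$. Since $B$ is irreducible, a section which vanishes on $U$ vanishes everywhere. ∎

### 3.2 Quantising the multitime action

Choose a Lagrangian section over $U$. The flows of the $H_i$, started on this section, give a covering $U\times\mathbb C^n\to X_U$ on which $\omega=dH_i\wedge dt^i$. A cycle $\Gamma\in H_1(X_b,\mathbb Z)$ acts by a translation $t\mapsto t+T_\Gamma(H)$.

Since $X_U$ retracts onto a Lagrangian fibre, $\omega$ has a smooth primitive $\theta$ there. The multitime action along $\Gamma$ is
$$\int_\Gamma\mathscr L=S_\Gamma-H_iT^i_\Gamma,\qquad S_\Gamma=\oint_\Gamma\theta .$$
By the closure relation, $S_\Gamma$ depends only on the homology class of $\Gamma$. Stokes' theorem then gives
$$S_{\Gamma+\Gamma'}=S_\Gamma+S_{\Gamma'},\qquad dS_\Gamma=T^i_\Gamma\,dH_i .\tag{3.1}$$
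In particular, $S_\Gamma$ is holomorphic.

**Lemma 3.2.** *There is a quantisation $\mathcal B_U$ of $X_U$ with an embedding of algebras $\mathcal O(U)[[\hbar]]\to H^0(X_U,\mathcal B_U)$ which lifts $\pi^*$.*

*Proof.* Use the Moyal product of the coordinates $(t,H)$ on the cover. The derivation
$$\hbar^{-1}[\,\cdot\,,S_\Gamma]_\star=T^i_\Gamma\partial_{t^i}+\hbar^2N_\Gamma$$
is a series of differential operators in $t$ whose coefficients depend only on $H$. All such operators commute with one another and with the translations above.

The time-one flow of this derivation is therefore $\exp(\hbar^2N_\Gamma)$ composed with translation by $T_\Gamma$. Being the flow of a derivation, it preserves the Moyal product. It also fixes every function of $H$. By (3.1), these flows form an action of $H_1(X_b,\mathbb Z)$, so the Moyal sheaf descends to $X_U$. ∎

### 3.3 The closure class

Given a twisted quantisation of $X$, let
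$$\kappa\in H^2(X_U,\mathbb C)[[\hbar]]=H^2(X_b,\mathbb C)[[\hbar]]$$
be the class (1.5) of its restriction to $X_U$, relative to $\mathcal B_U$. We call it the *closure class*.

**Lemma 3.3.** *If $H_1,\dots,H_n$ have commuting lifts in a quantisation of $X_U$, then its closure class is zero.*

*Proof.* By (Q1) and Lemma 1.1, we can choose the local identifications with $\mathcal B_U$ so that they take $\hat H_i$ to $H_i$. The $a_{ij}$ in (1.5) then commute with all the $H_i$, so they are independent of $t$.

Thus $a_{ij}=e^{h_{ij}}$ with $h_{ij}$ independent of $t$, and $\zeta_{ijk}=-(h_{ij}+h_{jk}-h_{ik})$. On $X_b$ the $h_{ij}$ are locally constant, so $\zeta$ restricts to a coboundary. ∎

In particular, any two models $\mathcal B_U$ have relative class zero. Hence $\kappa$ does not depend on the choices made in Section 3.2. It defines a global section of $R^2\pi_*\mathbb C[[\hbar]]$ over $B^\circ$.

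**Lemma 3.4.** *Consider a twisted quantisation of $X_U$ with $\kappa=0$.*

1. *If $c$ takes values in $\mathcal G^m$, its leading term is zero in $H^2(X_U,\mathcal O)$.*
2. *If $c=1$, the glued quantisation $\mathcal A$ admits an embedding of algebras $\mathcal O(U)[[\hbar]]\to H^0(X_U,\mathcal A)$ which lifts $\pi^*$.*

*Proof.* By Hodge theory, $H^1(X_b,\mathbb C)\to H^1(X_b,\mathcal O)$ is surjective for every $b\in U$. Since $U$ is Stein and contractible, the map
$$\mathcal O(U)\otimes H^1(X_U,\mathbb C)\longrightarrow H^1(X_U,\mathcal O)\tag{3.2}$$
is surjective. In other words, every $1$-cocycle of $\mathcal O$ is cohomologous to one with entries in $\mathcal O(U)$.

Since $\kappa=0$, we may multiply the $a_{ij}$ in (1.5) by constants so that
$$c_{ijk}=a_{ij}a_{jk}a_{ik}^{-1}.\tag{3.3}$$
Changing the local identifications by $\mathrm{Ad}(b_i)$ replaces $a_{ij}$ by $b_ia_{ij}b_j^{-1}$. This preserves both (3.3) and the leading term of $c$.

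Suppose that $c$ takes values in $\mathcal G^m$. We claim that, for each $r\le m$, we can arrange
$$a_{ij}=y_{ij}e^{h_{ij}},\qquad y_{ij}\in\mathcal G^r,\tag{3.4}$$
where $h$ is an additive cocycle with entries in $\mathcal O(U)[[\hbar]]$. For $r=0$, take $h=0$.

Assume (3.4) for some $r$. The $e^{h_{ij}}$ commute with one another and form a cocycle. By (1.2) and (3.3),
$$c_{ijk}\equiv y_{ij}y_{jk}y_{ik}^{-1}\pmod{\mathcal G^{r+1}}.\tag{3.5}$$
If $r<m$, the leading term of $y$ is therefore a cocycle. By (3.2), a change of identifications with $b_i\in\mathcal G^r$ turns it into a cocycle $h'$ with entries in $\mathcal O(U)$. Replacing $h$ by $h+\hbar^rh'$ gives (3.4) for $r+1$.

For $r=m$, equation (3.5) shows that the leading term of $c$ is a coboundary. This proves the first statement.

If $c=1$, the process continues for all $r$ and converges to $a_{ij}=e^{h_{ij}}$. The gluing maps then fix $\mathcal O(U)[[\hbar]]$ pointwise, which proves the second statement. ∎

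### 3.4 Adding the singular fibres

We can now state our second main result, which contains Theorem B.

**Theorem 3.5.** *Let $\pi:X\to B$ be an algebraically completely integrable system. For a quantisation $\mathcal A$ of $X$, the following are equivalent.*

1. *The closure class of $\mathcal A$ vanishes.*
2. *The algebra $H^0(X,\mathcal A)$ is commutative and maps onto $\mathcal O(B)$.*
3. *Some $n$ independent functions on $B$ have commuting lifts to $H^0(X,\mathcal A)$.*

*Moreover, a quantisation with these properties exists.*

*Proof.* Clearly (2) implies (3). If (3) holds, choose $U$ on which the given functions are coordinates. Lemma 3.3 gives $\kappa=0$ over $U$, and hence over the connected set $B^\circ$.

Assume (1). Every holomorphic function on $X_U$ comes from $U$, because the fibres are compact and connected. By Lemma 3.4(2) and induction on $m$,
$$H^0(X_U,\mathcal A/\hbar^m)=\mathcal O(U)[\hbar]/\hbar^m .\tag{3.6}$$
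The obstruction to lifting a section of $\mathcal A/\hbar^m$ over $X$ to a section of $\mathcal A/\hbar^{m+1}$ lies in $H^1(X,\mathcal O)$. It vanishes on $X_U$ by (3.6), so it vanishes on $X$ by Lemma 3.1. Thus every function on $B$ lifts to all orders.

The commutator of two global sections vanishes on $X_U$, again by (3.6). If it were nonzero, its first nonzero coefficient in $\hbar$ would be a holomorphic function on $X$ vanishing on an open set, which is impossible. This proves (2).

For existence, start with a twisted quantisation given by (Q3). Each coefficient of its closure class is invariant under the monodromy of $B^\circ$. Deligne's invariant cycle theorem [De1, Théorème 4.1.1] states that an invariant class in a smooth projective family extends to any smooth compactification of the total space.

Choose a compactification containing $X$. We obtain a cocycle $\zeta$ on $X$, with values in $\mathbb C[[\hbar]]$, whose class restricts to $\kappa$. Replacing $c$ by $e^{-\zeta}c$ preserves (1.3) and makes $\kappa=0$.

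Now suppose that $c$ takes values in $\mathcal G^m$, which is true for $m=0$. Its leading term defines a class in $H^2(X,\mathcal O)$. This class vanishes on $X_U$ by Lemma 3.4(1), and hence on $X$ by Lemma 3.1. A gauge transformation with values in $\mathcal G^m$ therefore moves $c$ into $\mathcal G^{m+1}$, without changing $\kappa$.

Our cover is acyclic for $\mathcal O$, so all these gauge transformations are defined on the same cover. Their composite converges. In the limit $c=1$, and we obtain a quantisation with $\kappa=0$. ∎

The argument also applies to singular phase spaces.

**Corollary 3.6.** *Let $\pi:X\to B$ be as in Section 3.1, but allow $X$ to have symplectic singularities in the sense of [Bea]. Then all functions on $B$ have commuting lifts in some quantisation of the smooth locus of $X$.*

*Proof.* By [BCHM], there is a projective crepant morphism $X'\to X$ with $X'$ terminal. It is an isomorphism over the smooth locus of $X$. The variety $X'$ is symplectic, and its singular locus has codimension at least four [Nam].

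This singular locus is a finite union of symplectic leaves [Kal]. Each leaf carries fewer than $n$ independent commuting functions, so none dominates $B$. The general fibre therefore lies in $X'_{\rm reg}$.

The singularities of $X'$ are rational and Gorenstein. Thus $R\rho_*K_{\tilde X}=\mathcal O_{X'}$ for a resolution $\rho:\tilde X\to X'$, and Kollár's theorem applied to $\tilde X$ gives Lemma 3.1 for $X'$.

On a Cohen–Macaulay space, removing an analytic set of codimension at least four does not change $H^i(\mathcal O)$ for $i\le2$ [Sch]. Hence Lemma 3.1 holds for $X'_{\rm reg}$ in these degrees. The proof of Theorem 3.5 used properness only over $B^\circ$ and through that lemma, so it applies to $X'_{\rm reg}$. ∎

## 4 Examples

We record three consequences of the general construction.

### 4.1 Systems in Darboux coordinates

**Corollary 4.1.** *Let $M$ be $\mathbb C^{2n}$, or a ball in it, symplectically embedded as an open subset of an algebraically completely integrable system. Then the Hamiltonians have Moyal-commuting lifts with coefficients holomorphic on $M$.*

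*Proof.* Restrict the quantisation of Theorem 3.5 to $M$. Its class relative to the Moyal algebra lies in $H^2(M,\mathbb C)[[\hbar]]=0$. Since $H^1(M,\mathcal O)=0$, the induction in Lemma 3.4 can be run with $h=0$. This gives an isomorphism with the Moyal algebra. ∎

In particular, every singular germ occurring in such a system is quantisable, however degenerate it is.

### 4.2 Hitchin systems

The moduli space of stable Higgs bundles of coprime rank and degree is smooth, and its Hitchin map is proper [Nit]. Theorem 3.5 quantises the system on this whole space, including the Higgs bundles whose underlying bundle is unstable.

The construction of [BeD] gives more explicit information on the cotangent part, namely actual differential operators. Our argument is formal in $\hbar$, but it uses no representation theory.

### 4.3 Lagrangian fibrations of hyperkähler manifolds

Let $\pi:Y\to P$ be a Lagrangian fibration of a projective hyperkähler manifold. Theorem 3.5 applies over every affine open subset of $P$.

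For Beauville–Mukai systems, this gives a quantisation which is regular across the singular fibres, whereas that of [ER] is birational. The theorem applies equally to fibrations of generalised Kummer varieties and to the intermediate Jacobian fibrations of cubic fourfolds [LSV]. No Lax matrix or spectral curve is required.

# Part IV. Conclusion

## 5 Perspectives and open questions

We have shown that Liouville integrability does not imply quantisability, and that algebraic complete integrability does. Three questions remain.

**Equidimensional systems.** Is every polynomial integrable system with equidimensional fibres quantisable? This would include systems in two degrees of freedom with equidimensional fibres. Our example does not decide the question, and we do not know the smallest number of degrees of freedom in which a counterexample exists.

**Algebraicity and convergence.** The corrections in Theorem 3.5 are holomorphic, and the series in $\hbar$ is formal. It would be useful to know when the corrections can be chosen algebraic and when the series terminates or converges.

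**Field theories.** A quantum Lagrangian multiform for the KdV hierarchy was recently constructed in [Yan]. An analogue of the closure class for Lagrangian two-forms might determine which integrable field theories admit such a quantisation.
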